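\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}

\title{A Liouville theorem for the Yamabe equation on groups of Iwasawa type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify all positive solutions of the Yamabe equation on the complex,
quaternionic and octonionic Heisenberg groups. No energy, decay or symmetry
condition is imposed. This settles a conjecture of Garofalo and Vassilev for all
groups of Iwasawa type, including the octonionic group, and removes the
integrability hypothesis from theorems of Jerison--Lee and
Ivanov--Minchev--Vassilev.
\end{abstract}

\section{Introduction}

By a theorem of Caffarelli, Gidas and Spruck (\cite{CGS}), every positive solution
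of $-\Delta u=u^{(n+2)/(n-2)}$ on $\mathbb{R}^n$, $n\geq3$, is a translate and
dilate of one explicit function. Their proof uses reflections. Now $\mathbb{R}^n$
is the boundary of real hyperbolic space with a point removed, and it is natural to
ask for the same classification on the boundaries of the other hyperbolic spaces,
where such reflections are not available.

Let $V$ and $Z$ be Euclidean spaces of dimensions $m\geq2$ and $k\geq1$, and let
$z\mapsto J_z$ be a linear map from $Z$ to the skew endomorphisms of $V$ with
$J_z^2=-|z|^2I$. The associated group of Heisenberg type is $G=V\times Z$, with
\[
(x,z)(x',z')=(x+x',\,z+z'+\tfrac12[x,x']),\qquad
\langle[x,x'],z\rangle=\langle J_zx,x'\rangle .
\]
Write $J_1,\dots,J_k$ for the images of an orthonormal basis of $Z$. We say that
$G$ is of \emph{Iwasawa type} if for every $v\in V$ the space
\[
K_v=\operatorname{span}\{v,J_1v,\dots,J_kv\}
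\]
is invariant under all $J_z$. This is the $J^2$ condition of \cite{CDKR}. It holds
exactly for the Heisenberg groups ($k=1$), the quaternionic Heisenberg groups
($k=3$) and the octonionic Heisenberg group ($k=7$, $m=8$).

Throughout this paper $G$ is of Iwasawa type and $Q=m+2k\geq4$. Repeated indices
are summed. For an orthonormal basis $e_i$ of $V$, the left invariant fields
\[
X_i=\partial_{x_i}+\tfrac12\langle J_ax,e_i\rangle T_a,\qquad T_a=\partial_{z_a},
\]
satisfy $[X_i,X_j]=\langle J_ae_i,e_j\rangle T_a$. We put $\nabla f=(X_if)e_i$,
$\dv v=X_iv_i$ and $\Delta=\dv\nabla$. The Yamabe equation on $G$ is
\begin{equation}\label{yam}
-\Delta u=\frac{m(Q-2)}4\,u^{\frac{Q+2}{Q-2}} .
\end{equation}
For $\lambda>0$ let
\[
h_\lambda(x,z)=\frac1\lambda\Big(\big(\lambda+\tfrac14|x|^2\big)^2+|z|^2\Big).
\]
The functions $g\mapsto h_\lambda(g_0^{-1}g)^{-(Q-2)/4}$ solve (\ref{yam}). We call
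them the \emph{standard solutions}.

Garofalo and Vassilev (\cite{GV}) conjectured that on a group of Heisenberg type
every positive solution of finite energy is standard. On groups of Iwasawa type
they proved this for solutions with partial symmetry. Without symmetry, two cases
are known, see \cite{JL} and \cite{IMV}.

\begin{theorem}
(D. Jerison and J. Lee; S. Ivanov, I. Minchev and D. Vassilev) On the Heisenberg
groups and on the quaternionic Heisenberg groups, every positive solution of
(\ref{yam}) with finite energy is standard.
\end{theorem}

The extremals of the Sobolev inequality are also known on the octonionic group
(\cite{CLZ}, following the method of \cite{FL}). That argument uses minimality and
does not apply to general solutions. As for the energy hypothesis, it was removed
in the lowest dimension in \cite{CLMR}.

\begin{theorem}
(G. Catino, Y. Y. Li, D. Monticelli and A. Roncoroni) On the three dimensional
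Heisenberg group, every positive solution of (\ref{yam}) is standard.
\end{theorem}

For the higher Heisenberg groups, \cite{CLMR} and Flynn--V\'etois (\cite{FV})
obtain the same conclusion under pointwise or integral conditions at infinity. We
show that no condition is needed, on any of the groups above.

\begin{theorem}\label{main}
Let $G$ be a group of Iwasawa type. Then every smooth positive solution of
(\ref{yam}) on $G$ is standard.
\end{theorem}

Nonnegative nontrivial weak solutions of finite energy are smooth and positive
(\cite{GV0}). Hence Theorem \ref{main} contains the conjecture of Garofalo and
Vassilev for groups of Iwasawa type. To our knowledge, on the octonionic group the
result is new even for solutions of finite energy.

Theorem \ref{main} follows from a local estimate. In (\ref{defE}) below we attach to
a solution a nonnegative function $\cE$, which depends on finitely many derivatives
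of $u$. For a solution on $G$, it vanishes identically only if the solution is
standard. Let $\Omega_R=\{|x|^4+|z|^2<R^4\}$.

\begin{theorem}\label{local}
There is a constant $C=C(m,k)$ such that every smooth positive solution of
(\ref{yam}) on a neighborhood of $\overline{\Omega}_R$ satisfies
\[
\int_{\Omega_{R/2}}u^{\frac{2Q}{Q-2}}\,\cE\leq\frac C{R^2}.
\]
\end{theorem}

Our method shares features with Munteanu's estimate for the bottom of the spectrum of a
K\"ahler manifold (\cite{M}). There, the Hessian of a positive solution is
integrated by parts in two ways, as the complex structure allows, with a power of
the solution as weight. The two formulas together control a term that neither one
controls alone, and the cut-off function is built from the solution. Here the
weighted Bochner formula contains the trace of the Hessian on the directions
$J_a\nabla u$, which has no sign. A second Bochner formula, twisted by the $J_a$,
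cancels it. This yields one divergence identity for all three families. For $k=1$,
identities of this kind are due to Jerison and Lee (\cite{JL}), who followed Obata.
Testing them against cut-off functions is the approach of \cite{CLMR} and
\cite{FV}.

The second ingredient is the choice of cut-off. At each point, $u$ agrees to first
order with a unique standard solution. Where $u$ is concentrated, we evaluate the
cut-off at the center of that solution instead of at the point itself. The gradient
of the cut-off is then controlled by $\cE$, so concentration costs nothing. On the
remaining set the solution obeys universal bounds.

\textbf{Remark}. The Iwasawa condition is used in an essential way. We do not
settle the conjecture for the other groups of Heisenberg type.

\section{The proofs}

We start with some notation. Constants $C$ depend only on $m$ and $k$, unless
further dependence is indicated. For $v,v'\in V$ put
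$(v\otimes v')e=\langle v',e\rangle v$. For a $V$-valued function $v$, let
$\nabla v$ be the endomorphism $e_j\mapsto X_jv$. For a field of endomorphisms $S$,
define $\Dv S$ by
\[
\dv(Sv)=\langle\Dv S,v\rangle+\tr(S\nabla v).
\]
Put $\Pi_v=v\otimes v+J_av\otimes J_av$. This is $|v|^2$ times the orthogonal
projection onto $K_v$. By the Iwasawa condition, $\Pi_v$ commutes with every $J_z$,
and $K_{v'}=K_v$ for $0\neq v'\in K_v$.

Let $u$ be a positive solution and $h=u^{-4/(Q-2)}$. Set
\[
p=\nabla h,\quad \zeta_a=\tfrac12T_ah,\quad J=\zeta_aJ_a,\quad
n=1+\frac{|p|^2}{4h},\quad W=n^2+|\zeta|^2,\quad \xi=\frac{np-Jp}h .
\]
Equation (\ref{yam}) becomes
\begin{equation}\label{heq}
\Delta h=m+(Q+2)(n-1).
\end{equation}
Define an endomorphism $D$ and vectors $B_a$ by
\begin{equation}\label{defD}
\nabla p=nI+J+\frac{\Pi_p}{2h}+D,\qquad \nabla\zeta_a=\tfrac12J_a\xi+B_a .
\end{equation}
The commutation relations show that the skew part of $\nabla p$ is $J$. Hence $D$
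is symmetric, and (\ref{heq}) says precisely that $\tr D=0$. Put
\[
A=\frac{Dp}{2h},\qquad F_a=\frac{DJ_ap}{2h},\qquad B=-J_aB_a,\qquad E=J_aF_a .
\]
Differentiating $n$, and using $\Pi_pp=|p|^2p$ and $T_ap=2\nabla\zeta_a$, we find
\begin{equation}\label{dn}
\nabla n=\tfrac12\xi+A,\qquad T_an=\frac{\langle B_a,p\rangle}h .
\end{equation}
Finally, let
\begin{equation}\label{defE}
\cE=\frac{n|D|^2}{2h}+|A|^2-2\langle F_a,B_a\rangle+3\sum_a|B_a|^2,\qquad
Y=nA+\zeta_a(3B_a-2F_a).
\end{equation}
The vectors $J_ap$ are orthogonal and have length $|p|$, and $n\geq|p|^2/4h$.
Therefore $\sum|F_a|^2\leq n|D|^2/h$. Since
$2\langle F_a,B_a\rangle\leq\frac25\sum|F_a|^2+\frac52\sum|B_a|^2$, we get
\begin{equation}\label{coer}
\cE\geq\frac{n|D|^2}{10h}+|A|^2+\frac12\sum_a|B_a|^2,\qquad
|Y|\leq C\sqrt{W\cE}.
\end{equation}

The first lemma describes the standard solution that is tangent to $u$ at a given
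point. Set
\[
\lambda=\frac hW,\qquad y=\lambda\xi,\qquad w=\lambda\zeta,\qquad
\sigma=\frac hn .
\]

\begin{lemma}\label{center}
(i) For the function $h_\lambda$ with constant $\lambda>0$, we have $D=0$ and
$B_a=0$. Every triple $(h,p,\zeta)\in(0,\infty)\times V\times Z$ is attained by some
$h_\lambda$ at some point.

(ii) For any solution, $|y|\leq2\sqrt\sigma$ and $|w|\leq\sigma$. Moreover
$\nabla y=I+\Xi$ and $\nabla w_a=\frac12J_ay+\Gamma_a$, where
\[
|\Xi|\leq C\sqrt{\sigma\cE/W},\qquad |\Gamma_a|\leq C\sigma\sqrt{\cE/W}.
\]

(iii) A solution on $G$ with $\cE\equiv0$ is standard.
\end{lemma}

\textbf{Proof of Lemma \ref{center}.} For any triple $(h,p,\zeta)$, the definitions
give
\begin{equation}\label{py}
p=(nI+J)y,\qquad |y|^2=\frac{|p|^2}W=4\lambda(n-1),\qquad h=h_\lambda(y,w).
\end{equation}
In particular $K_p=K_y$ and $|p|^2/h=|y|^2/\lambda$, so that
\begin{equation}\label{Pi}
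\Pi_p/h=\Pi_y/\lambda .
\end{equation}

For the function $h_\lambda$ at the point $(x,z)$, one computes
\[
\zeta=\frac z\lambda,\qquad n=1+\frac{|x|^2}{4\lambda},\qquad p=(nI+J)x,\qquad
\xi=\frac x\lambda .
\]
Thus $\nabla\zeta_a=J_ax/2\lambda$ and $\nabla p=nI+J+\Pi_x/2\lambda$. By
(\ref{Pi}), $D=0$ and $B_a=0$. In particular $h_\lambda$ solves (\ref{heq}). By
(\ref{py}), a given triple is attained by $h_\lambda$, with $\lambda=h/W$, at the
point $(y,w)$. This proves (i).

The bounds for $y$ and $w$ follow from $|p|^2\leq4hn$ and $W\geq n^2$.
Differentiate $p=(nI+J)y$ and use (\ref{defD}), (\ref{dn}) and (\ref{Pi}). The
result is
\[
(nI+J)\,\Xi=D-y\otimes A-J_ay\otimes B_a .
\]
The map $nI+J$ multiplies lengths by $\sqrt W$, and $|D|\leq C\sqrt{\sigma\cE}$ by
(\ref{coer}). This gives the bound for $\Xi$. Next,
$\nabla W=p/\lambda+2(nA+\zeta_aB_a)$, so
\begin{equation}\label{dl}
\nabla\lambda=-\frac{2\lambda}W(nA+\zeta_aB_a),\qquad
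\Gamma_a=\lambda B_a+\zeta_a\nabla\lambda .
\end{equation}
Hence $|\Gamma_a|\leq C\lambda\sqrt\cE\leq C\sigma\sqrt{\cE/W}$, which proves (ii).

Let $(\tilde y,\tilde w)$ be any smooth $G$-valued function, and put
$\Phi(g)=g\cdot(-\tilde y(g),-\tilde w(g))$. In the left invariant frame, the
derivative of $\Phi$ along $X_j$ has the horizontal and vertical components
\begin{equation}\label{dPhi}
e_j-X_j\tilde y\qquad\text{and}\qquad
[\tilde y,e_j]-X_j\tilde w-\tfrac12[\tilde y,X_j\tilde y].
\end{equation}
For $(\tilde y,\tilde w)=(y,w)$ these reduce to
\begin{equation}\label{dc}
-\Xi e_j\qquad\text{and}\qquad
-\big(\langle\Gamma_a,e_j\rangle\big)_a-\tfrac12[y,\Xi e_j].
\end{equation}
If $\cE\equiv0$, then (\ref{dl}) and (\ref{dc}) show that $\lambda$ and
$g\cdot(-y,-w)$ have vanishing horizontal derivatives. So they are constant. If
$g_0$ denotes the second constant, then $(y,w)=g_0^{-1}g$, and
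$h(g)=h_\lambda(g_0^{-1}g)$ by (\ref{py}). \textbf{Q.E.D.}

\medskip
The next lemma is the divergence identity.

\begin{lemma}\label{ident}
We have $\dv(h^{-Q/2}Y)=h^{-Q/2}\cE$.
\end{lemma}

\textbf{Proof of Lemma \ref{ident}.} For a vector $v$, write
$v_p=\langle v,p\rangle$ and $v_J=\langle v,Jp\rangle$. We will compute $\Dv D$ and
$\dv B_a$ from (\ref{heq}), (\ref{defD}) and (\ref{dn}). Each comes out as a sum of
terms containing $D$ or $B_b$, plus a remainder that is a universal function of
$(h,p,\zeta)$. The same computation applies to the functions $h_\lambda$, so by
Lemma \ref{center}(i) the remainder is zero. We therefore omit such remainders, and
write $\equiv$ when we do so.

Commuting derivatives gives
\[
\Dv(\nabla p)=\nabla\Delta h+2J_a\nabla\zeta_a\equiv(Q+2)A-2B .
\]
Also $\Dv(nI)\equiv A$ and $\Dv J=-J_a\nabla\zeta_a\equiv B$. Use the formula
$\Dv(v\otimes v)=(\dv v)v+(\nabla v)v$ for $v=p$ and $v=J_ap$. Since
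$\tr D=\tr(J_aD)=0$, it yields $\Dv(\Pi_p/2h)\equiv A+E$. Consequently
\begin{equation}\label{divD}
\Dv D=QA-3B-E .
\end{equation}

The symmetric part of $J_aJ_b$ is $-\delta_{ab}I$. Hence $\tr(J_aJ_bD)=0$, and
\[
h\dv(J_a\xi)\equiv\langle A,J_ap\rangle-\langle B_b,J_aJ_bp\rangle
=\langle A+B,J_ap\rangle+2\langle B_a,p\rangle .
\]
On the other hand, $T_a$ commutes with $\Delta$. By (\ref{heq}) and (\ref{dn}),
$2h\Delta\zeta_a=(Q+2)\langle B_a,p\rangle$. It follows that
\begin{equation}\label{divB}
2h\dv B_a=Q\langle B_a,p\rangle-\langle A+B,J_ap\rangle .
\end{equation}

Put $\cD v=2h^{1+Q/2}\dv(h^{-Q/2}v)=2h\dv v-Qv_p$. We apply $\cD$ to each of the
three parts of $Y$.

I. We have $\tr(D\nabla p)=|D|^2+\tr(D\Pi_p)/2h=|D|^2+A_p-E_p$. By (\ref{divD}),
\[
\cD A=\dv(Dp)-(Q+2)A_p=|D|^2-A_p-3B_p-2E_p .
\]
Since $2h\langle\nabla n,A\rangle=2h|A|^2+nA_p-A_J$, we obtain
\begin{equation}\label{I}
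\cD(nA)=n|D|^2+2h|A|^2-A_J-3nB_p-2nE_p .
\end{equation}

II. Note that $\zeta_aF_a=DJp/2h$ and $\nabla(Jp)=J\nabla p+J_ap\otimes\nabla\zeta_a$.
Because $J$ commutes with $\Pi_p$, the endomorphism $J\Pi_p$ is skew, and so
$\tr(DJ\nabla p)=0$. Furthermore
\[
\langle DJ_ap,\nabla\zeta_a\rangle=2h\langle F_a,B_a\rangle-h\langle E,\xi\rangle
=2h\langle F_a,B_a\rangle-nE_p+E_J .
\]
By (\ref{divD}),
\begin{equation}\label{II}
\cD(\zeta_aF_a)=\dv(DJp)-(Q+2)A_J
=2h\langle F_a,B_a\rangle-2A_J-3B_J-nE_p .
\end{equation}

III. We have $2h\langle\nabla\zeta_a,B_a\rangle=2h\sum|B_a|^2+nB_p-B_J$. By
(\ref{divB}),
\begin{equation}\label{III}
\cD(\zeta_aB_a)=2h\sum_a|B_a|^2-A_J-2B_J+nB_p .
\end{equation}

Add (\ref{I}), $-2$ times (\ref{II}) and $3$ times (\ref{III}). The terms in $A_J$,
$B_J$, $nB_p$ and $nE_p$ all cancel, leaving $\cD Y=2h\cE$. \textbf{Q.E.D.}

\medskip
In the next two lemmas $u$ is a solution on a neighborhood of
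$\overline\Omega$, where $\Omega=\Omega_1$. Let $dg$ be Lebesgue measure, and set
\[
r=1-|x|^4-|z|^2,\qquad d\mu=h^{-Q/2}dg=u^{\frac{2Q}{Q-2}}dg .
\]
For $0<\delta<1$ define
\[
S_\delta=\{g\in\Omega:\ \sigma>\delta^2r^2\}.
\]
We now construct the cut-off function.

\begin{lemma}\label{cut}
There is $\delta=\delta(m,k)>0$ such that
\[
\int_\Omega r^{Q+2}\cE\,d\mu\leq C\int_{S_\delta}r^QW\,d\mu .
\]
\end{lemma}

\textbf{Proof of Lemma \ref{cut}.} Until $\delta$ is fixed, constants do not depend
on it. Choose a smooth $\chi:\mathbb{R}\to[0,1]$ with $\chi=1$ on $(-\infty,1]$ and
$\chi=0$ on $[2,\infty)$. Define
\[
\theta=\chi\Big(\frac\sigma{\delta^2r^2}\Big),\qquad
\Phi(g)=g\cdot(-\theta y,-\theta w),\qquad \phi=(r\circ\Phi)^{Q+2}.
\]
Since $\sigma$ has a positive minimum on $\overline\Omega$, we have $\theta=0$ near
$\partial\Omega$. Thus $\phi$ is smooth on $\overline\Omega$ and vanishes on
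$\partial\Omega$.

Where $\theta\neq0$ we have $\sigma\leq2\delta^2r^2$, so $|y|+|w|\leq C\delta r$ by
Lemma \ref{center}. Hence, for small $\delta$,
\begin{equation}\label{rr}
r/2\leq r\circ\Phi\leq2r\qquad\text{on }\Omega .
\end{equation}
We claim that
\begin{equation}\label{grad}
|\nabla(r\circ\Phi)|\leq C\big(\mathbf 1_{S_\delta}+\delta r\sqrt{\cE/W}\big).
\end{equation}
The left invariant derivatives of $r$ are bounded on $\Omega$, so it is enough to
bound the components (\ref{dPhi}). There are three cases.

If $\sigma\leq\delta^2r^2$, then $\theta=1$ and $\nabla\theta=0$. Here
(\ref{grad}) follows from (\ref{dc}) and Lemma \ref{center}(ii).

If $\sigma\geq2\delta^2r^2$, then $\theta=0$ and $\nabla\theta=0$, and (\ref{grad})
is clear.

Suppose that $\delta^2r^2<\sigma<2\delta^2r^2$. By (\ref{dn}) and
$|\xi|=\sqrt W|p|/h$,
\[
|\nabla\theta|\leq C\Big(\frac1r+\frac{|p|}h+\frac{|\nabla n|}n\Big)
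\leq C\Big(\frac1r+\frac{\sqrt W|p|}{hn}+\frac{|A|}n\Big).
\]
Now $|y|=|p|/\sqrt W$, $|w|\leq h/\sqrt W$ and $|p|/n\leq2\sqrt\sigma$. Together
with $|y|+|w|\leq Cr$ and $\sigma\leq2$, these give
\[
(|y|+|w|)\,|\nabla\theta|\leq C\big(1+\sqrt{\sigma\cE/W}\big).
\]
By Lemma \ref{center}(ii), the same bound holds for $|\nabla y|+|\nabla w|$. So it
holds for the components (\ref{dPhi}) with
$(\tilde y,\tilde w)=(\theta y,\theta w)$. This proves the claim.

Multiply the identity of Lemma \ref{ident} by $\phi$ and integrate by parts. By
(\ref{coer}), (\ref{rr}) and (\ref{grad}),
\begin{align*}
\int_\Omega r^{Q+2}\cE\,d\mu&\leq C\int_\Omega|Y||\nabla\phi|\,d\mu\\
&\leq C\delta\int_\Omega r^{Q+2}\cE\,d\mu
+C\int_{S_\delta}r^{Q+1}\sqrt{W\cE}\,d\mu .
\end{align*}
All these integrals are finite. Fix $\delta$ so that $C\delta\leq\frac12$, and apply
the Schwarz inequality to the last term. \textbf{Q.E.D.}

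\medskip
From now on $\delta$ is fixed, and constants may depend on it. It remains to
estimate the integral over $S_\delta$.

\begin{lemma}\label{far}
For every $0<\kappa\leq\delta$,
\[
\int_{S_\delta}r^QW\,d\mu\leq C\kappa^2\int_\Omega r^{Q+2}\cE\,d\mu+\frac C{\kappa^2},
\]
where $C$ does not depend on $\kappa$.
\end{lemma}

\textbf{Proof of Lemma \ref{far}.} Recall that $W=n^2+|\zeta|^2$. On $S_\delta$ we
have $n<h/\delta^2r^2$, and in particular $h>\delta^2r^2$. Since $Q\geq4$,
\[
r^Qn^2h^{-Q/2}\leq\delta^{-4}r^{Q-4}h^{2-Q/2}\leq\delta^{-Q}\qquad
\text{on }S_\delta .
\]
So only the term $|\zeta|^2$ needs to be estimated.

We first derive a gradient bound. By (\ref{heq}), $\Delta h\geq3|p|^2/2h$. Multiply
by $r^2/(h+r^2)$ and integrate by parts. This gives
\[
\frac32\int_\Omega\frac{r^2|p|^2}{(h+r^2)^2}\,dg
\leq\int_\Omega\frac{r^2|p|^2}{(h+r^2)^2}\,dg+C\int_\Omega\frac{r|p|}{h+r^2}\,dg .
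\]
Hence $\int_\Omega r^2|p|^2(h+r^2)^{-2}dg\leq C$. Put
\[
\psi=\Big(\frac{r^2}{h+r^2}\Big)^{Q/2},\qquad
\omega=\frac{h}{h+\kappa^2r^2n}=\frac\sigma{\sigma+\kappa^2r^2}.
\]
As $Q\geq4$, the gradient bound implies
\begin{equation}\label{pb}
\int_\Omega\psi\,\frac{h+|p|^2}{r^2}\,dg
\leq\int_\Omega\Big(1+\frac{r^2|p|^2}{(h+r^2)^2}\Big)dg\leq C .
\end{equation}

Next, (\ref{defD}) and (\ref{dn}) give
\begin{gather*}
\dv(Jp)=-m|\zeta|^2+2kn(n-1)+B_p,\\
\langle\nabla h,Jp\rangle=0,\qquad
\langle\nabla n,Jp\rangle=-2(n-1)|\zeta|^2+A_J .
\end{gather*}
Regard $f=\psi\omega$ as a function of $h$, $n$ and $r$. Then
$\partial_nf=-(1-\omega)f/n$ and $|\partial_rf|\leq Cf/r$. In $\dv(fJp)$, the
coefficient of $-f|\zeta|^2$ is
\[
m-2(1-\omega)\frac{n-1}n\geq2\omega .
\]
Since $f$ vanishes on $\partial\Omega$, the integral of $\dv(fJp)$ is zero.
Therefore
\begin{equation}\label{zeta}
2\int_\Omega\psi\omega^2|\zeta|^2dg\leq C\int_\Omega\psi\omega
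\Big(n^2+|B||p|+\frac{(1-\omega)|p|}n|A||\zeta|+\frac{|p||\zeta|}r\Big)dg .
\end{equation}
The terms on the right are handled by the elementary bounds
\begin{gather*}
\omega n^2\leq\frac{hn}{\kappa^2r^2}\leq\frac{h+|p|^2}{\kappa^2r^2},\qquad
|B||p|\leq\kappa^2r^2|B|^2+\frac{|p|^2}{\kappa^2r^2},\\
\frac{(1-\omega)|p|}n\leq\frac{2\kappa^2r^2\sqrt\sigma}{\sigma+\kappa^2r^2}
\leq\kappa r .
\end{gather*}
Use Young's inequality to absorb the factor $\omega|\zeta|$ in the last two terms of
(\ref{zeta}). Then (\ref{coer}) and (\ref{pb}) yield
\[
\int_\Omega\psi\omega^2|\zeta|^2dg
\leq C\kappa^2\int_\Omega\psi\,r^2\cE\,dg+\frac C{\kappa^2}.
\]
On all of $\Omega$ we have $\psi\leq r^Qh^{-Q/2}$. On $S_\delta$ we have
$\omega\geq\frac12$ and $r^Qh^{-Q/2}\leq C\psi$. The lemma follows. \textbf{Q.E.D.}

\bigskip
\textbf{Proof of Theorem \ref{local}.} Suppose first that $R=1$. Combine Lemma
\ref{cut} with Lemma \ref{far}, and choose $\kappa=\kappa(m,k)$ small enough to
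absorb the term containing $\cE$. We obtain
\[
\int_\Omega r^{Q+2}\cE\,d\mu\leq C .
\]
Since $r\geq\frac{15}{16}$ on $\Omega_{1/2}$, this is the required estimate.

For general $R$, the function $h_{(R)}(x,z)=R^{-2}h(Rx,R^2z)$ solves (\ref{heq})
near $\overline\Omega_1$. Under this rescaling $n$, $\zeta$ and $D$ are unchanged,
while $A$, $F_a$ and $B_a$ are multiplied by $R$. Hence
$\cE_{(R)}(x,z)=R^2\cE(Rx,R^2z)$, and
\[
R^2\int_{\Omega_{R/2}}h^{-Q/2}\cE\,dg
=\int_{\Omega_{1/2}}h_{(R)}^{-Q/2}\cE_{(R)}\,dg\leq C .
\]
\textbf{Q.E.D.}

\bigskip
\textbf{Proof of Theorem \ref{main}.} Let $R\to\infty$ in Theorem \ref{local}. Since
$\cE\geq0$, we conclude that $\cE\equiv0$ on $G$. By Lemma \ref{center}(iii), $u$ is
a standard solution. \textbf{Q.E.D.}

\end{document}
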